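\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}

\newtheoremstyle{hdefinition}{\topsep}{\topsep}{\upshape}{}{\bfseries}{.}{ }%
  {\thmnumber{#2 }\thmname{#1}\thmnote{ \rm(#3)}}
\theoremstyle{hdefinition}
\newtheorem{df}[thrm]{Definition}
\newtheorem{remark}[thrm]{Remark}

\newcommand{\Pw}{\mathcal{P}(\omega)}
\newcommand{\covM}{\mathrm{cov}(\mathcal{M})}
\newcommand{\cofN}{\mathrm{cof}(\mathcal{N})}
\newcommand{\restrict}{\mathord{\upharpoonright}}

\begin{document}

\title{Medial limits and the property of Baire}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{medial limit} is a finitely additive probability measure on $\omega$ which vanishes on points and is universally measurable as a function on $\Pw$. Larson proved that under the Filter Dichotomy all universally measurable uniform filters have the property of Baire, and hence that there are no medial limits. We show that the strictly weaker principle of Near Coherence of Filters already rules out medial limits. We then produce models with no medial limits in which the cofinality of the null ideal is $\aleph_1$ and the continuum has any prescribed value of uncountable cofinality above $\aleph_1$. Finally, we show in ZFC that there is a universally measurable set of reals without the property of Baire. This answers a question of Mauldin, Preiss and von Weizs\"acker.
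\end{abstract}

\noindent 2020 Mathematics Subject Classification 03E35; 03E17; 28A05; 28A20

\section{Universally measurable sets}

A subset of a Polish space $X$ is \emph{universally measurable} if, for each Borel probability measure $\mu$ on $X$, it differs from some Borel set by a $\mu$-null set. Here a set is \emph{null} if it is contained in a Borel set of measure $0$. The universally measurable sets form a $\sigma$-algebra, and a real-valued function is called universally measurable if it is measurable for this $\sigma$-algebra. A set has the \emph{property of Baire} if it differs from some open set by a meager set. We identify $\Pw$ with the compact group $2^\omega$. Filters and ideals on $\omega$ are proper. A filter is \emph{uniform} if every cofinite set belongs to it.

We write $\mathfrak{c}$ for $2^{\aleph_0}$, $\mathfrak{d}$ for the dominating number, $\covM$ for the least number of meager sets covering $\omega^\omega$, and $\cofN$ for the cofinality of the ideal of Lebesgue null sets. Then
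$$\aleph_1 \leq \covM \leq \mathfrak{d} \leq \cofN \leq \mathfrak{c},$$
and $\cofN$ is the largest of the ten characteristics in Cicho\'n's diagram. Our general references are \cite{BaJu, Bl10, Ke}.

\begin{remark}\label{preim}
If $f \colon X \to Y$ is a Borel map between Polish spaces and $A \subseteq Y$ is universally measurable, then so is $f^{-1}[A]$. To check this for a measure $\mu$ on $X$, use the measurability of $A$ for the image of $\mu$ under $f$.
\end{remark}

\section{Medial limits}

By a \emph{mean} we understand a finitely additive function $m \colon \Pw \to [0,1]$ with $m(\omega) = 1$ which vanishes on finite sets. Following \cite{La}, a \emph{medial limit} is a universally measurable mean. Some authors also require that $m$ commute with integration (see 538Q of \cite{F5}). We do not assume this, and Corollary \ref{fubini} shows that it is automatic.

Medial limits were constructed from the Continuum Hypothesis by Christensen and by Mokobodzki (see \cite{Ch, Me}), and it is enough to assume that $\covM = \mathfrak{c}$ (538S of \cite{F5}). Larson \cite{La} proved that there are none if the Filter Dichotomy holds. We weaken this hypothesis in Section \ref{ncfsec}. The models used in \cite{La} satisfy $\mathfrak{d} = \mathfrak{c} = \aleph_2$, and even the weaker hypothesis implies that $\mathfrak{d} > \aleph_1$. In Section \ref{forcesec} we use a different method to get models in which $\cofN = \aleph_1$ and $\mathfrak{c}$ is as large as we like. Larson's argument goes by showing that universally measurable uniform filters have the property of Baire, and his paper ends with the question, from \cite{MaPrWe}, of whether the same can hold for all universally measurable sets. We show in Section \ref{bairesec}, which can be read independently, that it cannot.

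The rest of this section establishes the property of medial limits which will fail in our models. For ultrafilters, viewed as two-valued means, it was introduced by Baumgartner \cite{Bau}.

\begin{df}
A mean $m$ is \emph{nowhere dense} if for each sequence $\langle z_n : n \in \omega \rangle$ in $2^\omega$ and each $\epsilon > 0$ there is a nowhere dense $C \subseteq 2^\omega$ such that $m(\{ n \mid z_n \in C\}) > 1 - \epsilon$.
\end{df}

We write $\int r_n \, dm(n)$ for the integral of a bounded real sequence with respect to a mean $m$. If $m$ is a medial limit and $f_n$ $(n \in \omega)$ are uniformly bounded Borel functions on a Polish space, then $x \mapsto \int f_n(x)\, dm(n)$ is universally measurable. Indeed, when the values lie in $[0,1]$ this function is the uniform limit of the functions $\frac{1}{k}\sum_{j=1}^{k} m(\{ n \mid f_n(x) \geq j/k\})$, to which Remark \ref{preim} applies.

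The proof of the next lemma borrows the mass transport argument from percolation theory (see H\"aggstr\"om \cite{Ha}).

\begin{lem}\label{transport}
Let $m$ be a medial limit, let $\mu$ be a Borel probability measure on a Polish space $X$ and let $d \geq 3$ be an integer. If $U_n$ $(n \in \omega)$ are Borel sets with $\mu(U_n) \leq 1/d$, then
$$\int m(\{ n \mid x \in U_n\})\, d\mu(x) \leq 2/d.$$
\end{lem}

\begin{proof}
Let $T$ be the vertex set of the tree in which every vertex has $d$ neighbors, and let $\nu$ be the product measure $\mu^T$ on $X^T$. For a uniformly bounded sequence of Borel functions $f_n$ on $X^T$, put
$$\Lambda(f_n) = \int\!\!\int f_n(x)\, dm(n)\, d\nu(x).$$
Then $\Lambda$ is linear and $\Lambda(1) = 1$. If $f_n \leq g_n$ almost everywhere for each $n$, then $\Lambda(f_n) \leq \Lambda(g_n)$, since only countably many null sets are involved. Moreover, $\Lambda(f_n)$ is unchanged if every $f_n$ is composed with the same permutation of the coordinates.

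For $u \in T$, let $e^u_n$ be the characteristic function of $\{x \mid x(u) \in U_n\}$. The integral to be estimated is $\delta = \Lambda(e^u_n)$. The number $\beta = \Lambda(e^u_n e^v_n)$ is the same for all pairs of distinct vertices $u$, $v$. For any set $S$ of $k$ vertices we have
$$0 \leq \Lambda\Big(\big(\sum_{u \in S} (e^u_n - \delta)\big)^2\Big) = k(\delta - \delta^2) + k(k-1)(\beta - \delta^2).$$
As $k$ is arbitrary, $\beta \geq \delta^2$.

Given $n$ and $x$, call the connected components of $\{ u \in T \mid x(u) \in U_n\}$ \emph{clusters}. The probability that some path with $k$ edges starting at a given vertex lies in a cluster is at most $d(d-1)^{k-1}d^{-k-1}$, which tends to $0$. So for each $n$ and almost every $x$, all clusters are finite. For adjacent vertices $u$ and $v$, define $\theta^{uv}_n(x)$ as follows. If $u$ and $v$ lie in the same finite cluster, it is the proportion of the vertices of this cluster which are closer to $v$ than to $u$. Otherwise it is $0$. These are Borel functions, and almost everywhere
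$$\theta^{uv}_n + \theta^{vu}_n = e^u_n e^v_n \qquad \text{and} \qquad \sum_{v \text{ adjacent to } u} \theta^{uv}_n \leq e^u_n.$$
Some automorphism of the tree exchanges $u$ and $v$, so the equation gives $\Lambda(\theta^{uv}_n) = \beta/2$. The inequality then gives $d\beta/2 \leq \delta$. Thus $d\delta^2/2 \leq \delta$, and $\delta \leq 2/d$.
\end{proof}

The following is an analogue for means of the fact that measure-centering ultrafilters are nowhere dense (see \cite{Sh} and Section 538 of \cite{F5}).

\begin{thrm}\label{mednwd}
Every medial limit is nowhere dense.
\end{thrm}

\begin{proof}
Fix a medial limit $m$, points $z_n \in 2^\omega$ and an integer $d \geq 3$. Let $O \subseteq 2^\omega$ be a dense open set of Haar measure at most $1/d$. By Lemma \ref{transport} there is an $x$ such that $m(\{ n \mid x \in O + z_n\}) \leq 2/d$. The complement $C$ of $O + x$ is nowhere dense, and $m(\{n \mid z_n \in C\}) \geq 1 - 2/d$.
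\end{proof}

We record one more consequence of the lemma, which is not used below.

\begin{cor}\label{fubini}
If $m$ is a medial limit, $\mu$ is a Borel probability measure on a Polish space $X$ and $f_n \colon X \to [0,1]$ $(n \in \omega)$ are Borel, then
$$\int\!\!\int f_n(x)\, dm(n)\, d\mu(x) = \int\!\!\int f_n(x)\, d\mu(x)\, dm(n).$$
\end{cor}

\begin{proof}
Fix $d \geq 3$, let $k = d^3$, and define $g_n$ on $X^k$ by $g_n(x) = \frac{1}{k}\sum_{i<k} f_n(x_i) - \int f_n\, d\mu$. The difference of the two sides is $\int\!\int g_n\, dm(n)\, d\mu^k$. By Chebyshev's inequality each set $\{ x \mid |g_n(x)| > 1/d\}$ has measure at most $1/d$. By Lemma \ref{transport} the difference has absolute value at most $1/d + 2/d$.
\end{proof}

\section{Near Coherence of Filters}\label{ncfsec}

For a filter $F$ on $\omega$ and a function $h \colon \omega \to \omega$, let $h(F) = \{ y \subseteq \omega \mid h^{-1}[y] \in F\}$. The Filter Dichotomy asserts that each nonmeager uniform filter $F$ has a finite-to-one image $h(F)$ which is an ultrafilter.

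\begin{df}
\emph{Near Coherence of Filters} (NCF) is the statement that for all uniform filters $F$ and $G$ on $\omega$ there is a finite-to-one $h \colon \omega \to \omega$ such that $h(F) \cup h(G)$ is contained in a filter.
\end{df}

A nonprincipal ultrafilter $U$ is a \emph{P-point} if for any countably many members of $U$ there is a member of $U$ contained modulo finite in each of them. Finite-to-one images of P-points are P-points. Blass \cite{Bl86} introduced NCF, and showed that it implies both $\mathfrak{d} > \aleph_1$ and the existence of P-points. The Filter Dichotomy implies NCF (see \cite{BlLa}), and Mildenberger and Shelah \cite{MiSh} proved that the converse can fail.

Finite-to-one images of means are studied in \cite{BCM, BMMS}. The first step of the argument below is the folklore fact that a P-point in the support of a mean is an atom.

\begin{thrm}\label{ppoint}
Let $m$ be a medial limit, let $F = \{ x \subseteq \omega \mid m(x) = 1\}$, and let $h \colon \omega \to \omega$ be a function whose fibers have $m$-measure $0$. Then $h(F)$ is not contained in any P-point.
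\end{thrm}

\begin{proof}
By Remark \ref{preim}, $m'(y) = m(h^{-1}[y])$ defines a medial limit, and its sets of measure $1$ are the members of $h(F)$. Suppose that $U \supseteq h(F)$ is a P-point, and let $c = \inf \{ m'(y) \mid y \in U\}$. Since $U$ is a P-point and $m'$ vanishes on finite sets, the infimum is attained at some $y \in U$. We have $c > 0$, as otherwise $\omega \setminus y \in h(F) \subseteq U$.

If $x \in U$ then $m'(x \cap y) = c$. If $x \notin U$ then $m'(y \setminus x) = c$, so $m'(x \cap y) = 0$. Therefore $U = \{ x \mid m'(x \cap y) > 0\}$ is universally measurable. This contradicts Sierpi\'nski's theorem \cite{Si} that no nonprincipal ultrafilter is measurable for Haar measure.
\end{proof}

\begin{cor}
NCF implies that there are no medial limits.
\end{cor}

\begin{proof}
Let $F$ be as in Theorem \ref{ppoint}. By NCF there are a P-point $U$ and a finite-to-one $h$ such that $h(F) \cup h(U)$ is contained in a filter. Then $h(F)$ is contained in the P-point $h(U)$.
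\end{proof}

By extending $F$ to an ultrafilter, one sees that it also suffices to assume that every nonprincipal ultrafilter has a finite-to-one image which is a P-point.

\section{A variant of Silver forcing}\label{forcesec}

Shelah \cite{Sh} proved that consistently there are no nowhere dense ultrafilters, and Cancino-Manr\'iquez and Zapletal \cite{CaZa} obtained this with $\mathfrak{c} > \aleph_2$. Their forcings take as parameters the ultrafilters to be destroyed. We have to deal with all means, and we do so with a product of copies of a single suborder of Silver forcing. The plan follows the proof by Chodounsk\'y and Guzm\'an \cite{ChGu} that there are no P-points in Silver extensions. From their paper we take the idea of using some free places of a condition to control the generic object on the intervals which follow them. We also take the choice of the coordinate $\alpha$ in the proof of Theorem \ref{nonwd}, from an argument that they credit to Zapletal. Where they count modulo an integer, we multiply in a group of homeomorphisms.

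There are only countably many nonempty proper clopen subsets of $2^\omega$, and each is homeomorphic to $2^\omega$. So we may fix a countable group $\Gamma$ of homeomorphisms of $2^\omega$ which acts transitively on these sets. Let $\langle \tau_i : i \in \omega\rangle$ list $\Gamma$, with each element appearing infinitely often. For $a \subseteq \omega$ and $i, k \in \omega$, let
$$w_k(a) = \prod_{j \in a \cap k} \tau_j \qquad \text{and} \qquad \ell_a(i) = w_i(a)\, \tau_i\, w_i(a)^{-1}.$$
In all such products the indices increase from left to right. We call $\ell_a(i)$ the \emph{label} of $i$ over $a$. It depends only on $i$ and $a \cap i$. An induction on $k$ shows that, for disjoint $a, e \subseteq \omega$,
\begin{equation}\label{cocycle}
w_k(a \cup e) = \Big(\prod_{i \in e \cap k} \ell_a(i)\Big)\, w_k(a).
\end{equation}

\begin{df}
The conditions of $\mathbb{Q}$ are the pairs $(a,b)$ of disjoint subsets of $\omega$ such that for each $\sigma \in \Gamma$ there are infinitely many $i \in b$ with $\ell_a(i) = \sigma$. We let $(a',b') \leq (a,b)$ if $a \subseteq a'$ and $a' \cup b' \subseteq a \cup b$. For a cardinal $\kappa$, $\mathbb{P}_\kappa$ is the countable support product of $\kappa$ copies of $\mathbb{Q}$.
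\end{df}

\begin{remark}\label{finch}
If $(a,b) \in \mathbb{Q}$, and $a'$ and $b'$ are disjoint sets differing finitely from $a$ and $b$ respectively, then $(a',b') \in \mathbb{Q}$. The reason is that $w_i(a')w_i(a)^{-1}$ has the same value $\pi$ for all large $i$, and for these $i$ we have $\ell_{a'}(i) = \pi \ell_a(i) \pi^{-1}$.
\end{remark}

The weakest condition of $\mathbb{Q}$ is $(\emptyset, \omega)$. For $p \in \mathbb{P}_\kappa$ we write $p(\alpha) = (a^p_\alpha, b^p_\alpha)$. A generic filter $G$ gives sets $g_\alpha = \bigcup_{p \in G} a^p_\alpha$, and $a^p_\alpha \subseteq g_\alpha \subseteq a^p_\alpha \cup b^p_\alpha$ for all $p \in G$. Closed sets from the ground model are reinterpreted in the extension as usual.

A \emph{free place} of $p$ is a pair $(\alpha, i)$ with $i \in b^p_\alpha$, and its label in $p$ is the label of $i$ over $a^p_\alpha$. Suppose that $H$ is a finite set of free places of $p$ and $t \subseteq H$. We form $p[t]$ by removing $i$ from $b^p_\alpha$ for each $(\alpha,i) \in H$, and adding $i$ to $a^p_\alpha$ for each $(\alpha, i) \in t$. By Remark \ref{finch}, each $p[t]$ is a condition, and every extension of $p$ is compatible with one of them.

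\begin{lem}\label{fusion}
Let $p \in \mathbb{P}_\kappa$, let $\dot{f}$ be a name for a function from $\omega$ to the ordinals, and let $\dot{C}$ be a name for a nowhere dense subset of $2^\omega$. Then there exist $q \leq p$, sets $H_n$ $(n \in \omega)$ and a closed nowhere dense set $C$ such that
\begin{enumerate}
\item $H_n$ is a set of $n$ free places of $q$;
\item for each $t \subseteq H_n$, the corresponding condition $q[t]$ decides $\dot{f}(n)$;
\item $q$ forces that $\dot{C} \subseteq C$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a finite set $H$ of free places of a condition $r$ \emph{initial} for $r$ if, whenever $(\alpha, i) \in H$, every free place $(\alpha, j)$ of $r$ with $j < i$ is in $H$. Suppose that $H$ is initial for $r$, that $r' \leq r$, and that the members of $H$ are free in $r'$. Then $H$ is initial for $r'$, and $a^{r'}_\alpha \cap i = a^r_\alpha \cap i$ for all $(\alpha, i) \in H$. In particular the members of $H$ have the same labels in $r'$ as in $r$.

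Let $B_n$ $(n \in \omega)$ list the nonempty clopen subsets of $2^\omega$. We may assume that $p$ has nonempty support. We build conditions $p = p_0 \geq p_1 \geq \cdots$ and sets $\emptyset = H_0 \subseteq H_1 \subseteq \cdots$ with $H_n$ initial for $p_n$. At step $n$ we attend to a pair $(\alpha_n, \sigma_n)$, with $\alpha_n$ in the support of $p_n$ and $\sigma_n \in \Gamma$. By the usual bookkeeping we arrange that each member of $S \times \Gamma$ is attended to infinitely often, where $S$ is the union of the supports of the conditions $p_n$.

Step $n$ begins with $r = p_n$ and $B = B_n$, and treats each $t \subseteq H_n$ in turn. Choose a condition $s \leq r[t]$ and a nonempty clopen $B' \subseteq B$ such that $s$ decides $\dot{f}(n)$ and forces that $\dot{C} \cap B' = \emptyset$. Let $r'$ be obtained from $s$ by making the members of $H_n$ free again, that is, by removing $i$ from $a^s_\alpha$ and adding it to $b^s_\alpha$ for each $(\alpha,i) \in H_n$. This is a condition by Remark \ref{finch}, and we have $r' \leq r$ and $r'[t] = s$. Replace $r$ with $r'$ and $B$ with $B'$.

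When every $t$ has been treated, let $B^*_n$ be the final value of $B$. Choose a free place $(\alpha_n, i)$ of $r$ with label $\sigma_n$, with $i$ above all second coordinates of members of $H_n$, and add it to $H_n$ to form $H_{n+1}$. Let $p_{n+1}$ be obtained from $r$ by deleting from $b^r_{\alpha_n}$ each $j < i$ with $(\alpha_n, j) \notin H_n$. This changes no labels, and $H_{n+1}$ is initial for $p_{n+1}$.

Finally, let $q$ be trivial outside $S$, and for $\alpha \in S$ let
$$a^q_\alpha = \bigcup_{n \in \omega} a^{p_n}_\alpha \qquad \text{and} \qquad b^q_\alpha = \Big\{ i \mid (\alpha, i) \in \bigcup_{n \in \omega} H_n\Big\}.$$
These sets are disjoint, and by the first paragraph the place added at step $n$ has label $\sigma_n$ in $q$. So $q$ is a condition below every $p_n$. It satisfies the lemma with $C = 2^\omega \setminus \bigcup_{n \in \omega} B^*_n$.
\end{proof}

\begin{lem}\label{cards}
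Assume the Continuum Hypothesis, and suppose that $\kappa = \kappa^{\aleph_0} \geq \aleph_2$. Then $\mathbb{P}_\kappa$ is $\aleph_2$-c.c., preserves cardinals, and forces that $\cofN = \aleph_1$ and $\mathfrak{c} = \kappa$.
\end{lem}

\begin{proof}
By the $\Delta$-system lemma, among any $\aleph_2$ conditions there are two which agree on the intersection of their supports, and these are compatible. By Lemma \ref{fusion}, for each function $f$ from $\omega$ to the ordinals in the extension there is a sequence $\langle S_n : n \in \omega \rangle$ in the ground model with $|S_n| \leq 2^n$ and $f(n) \in S_n$ for all $n$. Thus $\aleph_1$ is preserved, and so are all cardinals. This also says that $\mathbb{P}_\kappa$ has the Sacks property, which implies that every Lebesgue null set in the extension is contained in a null Borel set coded in the ground model (see Sections 2.3 and 6.3 of \cite{BaJu}). Hence $\cofN = \aleph_1$ in the extension.

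The sets $g_\alpha$ are distinct, by genericity and Remark \ref{finch}, so $\mathfrak{c} \geq \kappa$. By Lemma \ref{fusion}, each member of $2^\omega$ in the extension is determined by $\langle g_\alpha : \alpha < \kappa \rangle$ together with a ground model sequence of finite sets $H_n \subseteq \kappa \times \omega$ and functions from $\mathcal{P}(H_n)$ to $2$. There are only $\kappa$ such sequences.
\end{proof}

The next lemma is the combinatorial core of the argument. It gives an extension of a condition which keeps the generic sequence of homeomorphisms away from a given nowhere dense set, except on a certain set of indices. It does this in many ways, with disjoint exceptional sets.

\begin{lem}\label{steer}
Let $(a,b) \in \mathbb{Q}$, let $C \subseteq 2^\omega$ be closed and nowhere dense, let $O$ be a nonempty proper clopen subset of $2^\omega$ and let $L$ be a positive integer. Then there exist conditions $(a_j, b_j) \leq (a,b)$ and pairwise disjoint sets $Z_j \subseteq \omega$ $(j < L)$ such that the following holds for each $j < L$ and all but finitely many $k \in \omega \setminus Z_j$: whenever $a_j \subseteq g \subseteq a_j \cup b_j$, the homeomorphism $w_k(g) w_k(a)^{-1}$ maps $2^\omega \setminus O$ into $2^\omega \setminus C$.
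\end{lem}

\begin{proof}
We choose members $i_0 < i'_0 < i_1 < i'_1 < \cdots$ of $b$ recursively. At step $n$, let
$$e_n = \{ i'_l \mid l < n \text{ and } l \equiv n \ (\mathrm{mod}\ L)\}.$$
Since $(a \cup e_n, b \setminus e_n)$ is a condition, there is an $i_n \in b$, above all the numbers chosen so far, whose label over $a \cup e_n$ is $\tau_{\lfloor n/L \rfloor}$. Let $\Pi_n$ be the finite set of all products $\prod_{i \in e} \ell_a(i)$ with $e \subseteq b \cap (i_n + 1)$. The set $\bigcup_{\pi \in \Pi_n} \pi^{-1}[C]$ is nowhere dense, so it misses some nonempty proper clopen set. Hence there is a $\gamma_n \in \Gamma$ such that
\begin{equation}\label{avoid}
\pi\gamma_n[2^\omega \setminus O] \cap C = \emptyset \quad \text{for all } \pi \in \Pi_n.
\end{equation}
Choose $i'_n \in b$ above $i_n$ with $\ell_a(i'_n) = \gamma_n$.

For $j < L$, with congruences taken modulo $L$, put
$$a_j = a \cup \{ i'_n \mid n \equiv j\}, \qquad b_j = \{ i_n \mid n \equiv j\}, \qquad Z_j = \bigcup_{n \equiv j} (i_n, i'_n].$$
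The sets $Z_j$ are pairwise disjoint. If $n \equiv j$ then $a_j \cap i_n = (a \cup e_n) \cap i_n$, so the label of $i_n$ over $a_j$ is $\tau_{\lfloor n/L \rfloor}$. Thus $(a_j, b_j)$ is a condition, and it extends $(a,b)$.

Now suppose that $k > i_j$, that $k \notin Z_j$ and that $a_j \subseteq g \subseteq a_j \cup b_j$. Let $n \equiv j$ be largest such that $i_n < k$. Then $i'_n < k \leq i_{n+L}$. So $i'_n$ is the largest member of $(g \setminus a) \cap k$, and all the other members belong to $b \cap (i_n + 1)$. By (\ref{cocycle}), $w_k(g)w_k(a)^{-1} = \pi\gamma_n$ for some $\pi \in \Pi_n$, and (\ref{avoid}) finishes the proof.
\end{proof}

For a fixed $k$ the conclusion of Lemma \ref{steer} concerns only $g \cap k$, so it continues to hold for sets $g$ in forcing extensions.

\begin{thrm}\label{nonwd}
Assume the Continuum Hypothesis, and suppose that $\kappa = \kappa^{\aleph_0} \geq \aleph_2$. Then $\mathbb{P}_\kappa$ forces that for every mean $m$ there is a sequence $\langle z_k : k \in \omega \rangle$ in $2^\omega$ such that $m(\{ k \mid z_k \in C\}) = 0$ for all nowhere dense $C \subseteq 2^\omega$.
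\end{thrm}

\begin{proof}
Let $\dot{m}$ be a name for a mean. For each $y \subseteq \omega$ in the ground model and each integer $L \geq 2$, fix a maximal antichain $A_{y,L}$ of conditions deciding whether $\dot{m}(y) \leq 1/L$. There are $\aleph_1$ of these antichains, each of size at most $\aleph_1$. So we may fix an $\alpha < \kappa$ which is not in the support of any of their members. This choice has the following consequence.

\begin{itemize}
\item[$(*)$] If $p \in \mathbb{P}_\kappa$ and $y_0, \ldots, y_{L-1}$ are pairwise disjoint subsets of $\omega$ in the ground model, then there exist $j < L$ and $p' \leq p$ such that $p'(\alpha) = p(\alpha)$ and $p'$ forces that $\dot{m}(y_j) \leq 1/L$.
\end{itemize}
Indeed, for some $j$ there is an $s \leq p$ forcing that $\dot{m}(y_j) \leq 1/L$, and we may assume that $s$ extends some $r \in A_{y_j, L}$. Then $r$ forces the same inequality. Let $p'$ agree with $p$ at $\alpha$ and with $s$ elsewhere. Since $r(\alpha)$ is trivial, $p'$ extends both $p$ and $r$.

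Fix a point $z \in 2^\omega$, and let $\dot{z}_k$ be a name for $w_k(g_\alpha)(z)$. Let $\dot{C}$ be a name for a nowhere dense set and let $L \geq 2$. It is enough to show that each condition $p$ has an extension forcing that $\dot{m}(\{ k \mid \dot{z}_k \in \dot{C}\}) \leq 2/L$. By Lemma \ref{fusion} we may assume that $p$ forces $\dot{C} \subseteq C$, for some closed nowhere dense set $C$ from the ground model. Let $(a,b) = p(\alpha)$.

Partition $2^\omega$ into $L$ nonempty clopen sets. By $(*)$ there are a piece $O$ of this partition and a condition $p' \leq p$ with $p'(\alpha) = (a,b)$ which forces that $\dot{m}(Y) \leq 1/L$, where
$$Y = \{ k \mid w_k(a)(z) \in O\}.$$
Apply Lemma \ref{steer} to $(a,b)$, $C$, $O$ and $L$. By $(*)$ again, there are $j < L$ and a condition $p'' \leq p'$ with $p''(\alpha) = (a,b)$ which forces that $\dot{m}(Z_j) \leq 1/L$. Let $q \leq p''$ be obtained by replacing the $\alpha$th coordinate with $(a_j, b_j)$. For all but finitely many $k \notin Y \cup Z_j$, the condition $q$ forces that
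$$\dot{z}_k = w_k(g_\alpha)w_k(a)^{-1}\big(w_k(a)(z)\big) \notin C.$$
As means vanish on finite sets, $q$ is as required.
\end{proof}

Theorems \ref{mednwd} and \ref{nonwd} and Lemma \ref{cards} now give our main consistency result.

\begin{cor}\label{nomed}
Assume the Continuum Hypothesis, and suppose that $\kappa = \kappa^{\aleph_0} \geq \aleph_2$. Then there is a cardinal-preserving forcing extension in which $\cofN = \aleph_1$, $\mathfrak{c} = \kappa$, and there are neither medial limits nor nowhere dense ultrafilters.
\end{cor}

Over a model of the Generalized Continuum Hypothesis, $\kappa$ can be any cardinal above $\aleph_1$ of uncountable cofinality. No other value is possible, by K\"onig's theorem and the theorem of Christensen and Mokobodzki. The corollary also shows that in the sufficient condition $\covM = \mathfrak{c}$ one cannot replace $\mathfrak{c}$ with any characteristic from Cicho\'n's diagram.

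The method of \cite{La} could not have been used here, since the models of Corollary \ref{nomed} contain nonmeager universally measurable filters. To show this we use Talagrand's criterion \cite{Ta}: an ideal containing the finite sets is meager if and only if there is a partition of $\omega$ into finite intervals such that no member of the ideal contains infinitely many of the intervals.

\begin{thrm}
If $\mathfrak{d} = \aleph_1$, then there is a nonmeager universally measurable uniform filter on $\omega$.
\end{thrm}

\begin{proof}
An interval partition $P$ \emph{dominates} an interval partition $R$ if all but finitely many intervals of $P$ contain an interval of $R$. Since $\mathfrak{d} = \aleph_1$, there are interval partitions $P_\alpha$ $(\alpha < \omega_1)$ such that each interval partition is dominated by $P_\alpha$ for all sufficiently large $\alpha$ (see Section 2 of \cite{Bl10}). We choose sets $A_\alpha$, each a union of infinitely many intervals of $P_\alpha$, so that for every finite nonempty $t \subseteq \omega_1$ the set $A(t) = \bigcup_{\alpha \in t} A_\alpha$ misses infinitely many intervals of $P_{\min t}$. At stage $\alpha$ there are countably many $t$ with maximum $\alpha$, and for each of them $A(t \setminus \{\alpha\})$ misses infinitely many intervals of $P_{\min t}$. Moving from left to right, we alternately put an interval of $P_\alpha$ into $A_\alpha$ and keep one of these missed intervals out of it, serving each $t$ infinitely often.

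The sets $A_\alpha$ and the finite sets generate a proper ideal $I$, which is nonmeager by Talagrand's criterion. Let $\mu$ be a Borel probability measure on $\Pw$. For each finite $s \subseteq \omega_1$, choose an interval partition $R_s$ such that the set of $x$ for which $x \setminus A(s)$ is infinite and misses the $n$th interval has measure at most $2^{-n}$. For almost every $x$, then, $x \setminus A(s)$ is finite or meets all but finitely many intervals of $R_s$. By closing off, fix $\delta < \omega_1$ such that $P_\alpha$ dominates $R_s$ whenever $s \subseteq \delta \leq \alpha$.

If $x \in I$, then $x \setminus (A(s) \cup A(t))$ is finite for some finite $s \subseteq \delta$ and some finite nonempty $t \subseteq \omega_1 \setminus \delta$. It follows that $x \setminus A(s)$ misses infinitely many intervals of $R_s$. So, outside a null set, $I$ agrees with the Borel ideal generated by the finite sets and the sets $A_\alpha$ $(\alpha < \delta)$. The filter dual to $I$ is as required.
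\end{proof}

\section{The property of Baire}\label{bairesec}

A \emph{semifilter} is a proper subset of $\Pw$ closed under supersets and finite changes. Larson \cite{La} extended his theorem on filters by showing that, consistently, every universally measurable semifilter has the property of Baire. Mauldin, Preiss and von Weizs\"acker \cite{MaPrWe} had asked whether this can hold for all universally measurable sets, and the question is recorded as open in \cite{La, LaSh}. Counterexamples were known under additional hypotheses, such as the existence of a medial limit (see also \cite{LaSh}). We give one in ZFC, and it is closed under finite changes.

The point is that $\covM$ many meager sets are enough to carry all measures, while unions of fewer than $\covM$ many closed sets are measurable. For the first fact we use the theorem of Bartoszy\'nski and Miller (Theorem 2.4.1 of \cite{BaJu}) that there is a set $\mathcal{F} \subseteq \omega^\omega$ of cardinality $\covM$ such that for each $g \in \omega^\omega$ some $f \in \mathcal{F}$ satisfies $f(i) \neq g(i)$ for all but finitely many $i$. The passage to blocks in the next proof is a standard device from the same circle of ideas, and the lemma is related to the results on $\covM$ in random extensions in Section 3.2 of \cite{BaJu}.

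\begin{lem}\label{carry}
There are meager $F_\sigma$ sets $E_\alpha \subseteq \Pw$ $(\alpha < \covM)$, each closed under finite changes, such that every Borel probability measure on $\Pw$ gives measure $1$ to some $E_\alpha$.
\end{lem}

\begin{proof}
Let $\mathcal{F}$ be as above, and partition $\omega$ into intervals $I_n$ with $|I_n| = 2^n$. For each $f \in \mathcal{F}$, the set
$$M_f = \{ x \in \omega^\omega \mid x \restrict I_n \neq f \restrict I_n \text{ for all but finitely many } n\}$$
is meager. Let $\mu$ be a Borel measure on $\omega^\omega$ of total mass at most $1$, and let $S_n$ be the set of $s \colon I_n \to \omega$ such that $\mu(\{ x \mid x \restrict I_n = s\}) > 2^{-n}$. Then $|S_n| < 2^n$, so there is a $g \in \omega^\omega$ which, for every $n$, agrees with each member of $S_n$ at some point of $I_n$. Choose $f \in \mathcal{F}$ agreeing with $g$ at only finitely many points. Then $f \restrict I_n \notin S_n$ for all large $n$. By the Borel--Cantelli lemma, the complement of $M_f$ is $\mu$-null.

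Now identify $\omega^\omega$ with the space of infinite subsets of $\omega$ by a homeomorphism. The union of $M_f$ with the collection of finite sets is meager in $\Pw$, and is therefore contained in a meager $F_\sigma$ set closed under finite changes. Choosing one such set for each $f \in \mathcal{F}$ gives the required family.
\end{proof}

The second fact is well known (see \cite{BaSh}). We give the short proof, as we need it for arbitrary measures.

\begin{lem}\label{unions}
Let $\mu$ be a Borel probability measure on $\Pw$, and let $\mathcal{E}$ be a family of fewer than $\covM$ many $F_\sigma$ sets. Then there is a countable $\mathcal{E}_0 \subseteq \mathcal{E}$ such that $\bigcup \mathcal{E} \setminus \bigcup \mathcal{E}_0$ is $\mu$-null.
\end{lem}

\begin{proof}
We show first that a union of fewer than $\covM$ many closed null sets is null. Fix $\epsilon > 0$, and for each $n$ let $U_{n,i}$ $(i \in \omega)$ list the clopen sets of measure less than $\epsilon 2^{-n-1}$, allowing repetitions. If $K$ is closed and null, then $\{ y \in \omega^\omega \mid \exists n\ K \subseteq U_{n,y(n)}\}$ is dense and open. Fewer than $\covM$ many such sets have a common element $y$. The set $\bigcup_{n} U_{n,y(n)}$ has measure at most $\epsilon$ and covers all the corresponding sets $K$.

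Now choose a countable $\mathcal{E}_0 \subseteq \mathcal{E}$ whose union $B$ has the largest possible measure. Then $E \setminus B$ is null for each $E \in \mathcal{E}$. If $K$ is a closed set disjoint from $B$, then $K \cap \bigcup \mathcal{E}$ is a union of fewer than $\covM$ many closed null sets, so it is null. Countably many such sets $K$ cover the complement of $B$ up to a null set.
\end{proof}

\begin{thrm}\label{partition}
There are pairwise disjoint, meager, universally measurable sets $D_\alpha$ $(\alpha < \covM)$ with union $\Pw$, each closed under finite changes, such that every Borel probability measure on $\Pw$ gives measure $1$ to the union of countably many of them.
\end{thrm}

\begin{proof}
With $E_\alpha$ as in Lemma \ref{carry}, let $D_\alpha = E_\alpha \setminus \bigcup_{\beta < \alpha} E_\beta$. These sets are pairwise disjoint, meager and closed under finite changes. They are universally measurable by Lemma \ref{unions}. They cover $\Pw$, as one sees by applying Lemma \ref{carry} to point masses.

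Fix a Borel probability measure $\mu$. By Lemma \ref{unions}, each $E_\alpha$ is covered, up to a null set, by $D_\alpha$ and countably many sets $E_\beta$ with $\beta < \alpha$. By induction on $\alpha$, each $E_\alpha$ is therefore covered up to a null set by countably many sets $D_\beta$. Since some $E_\alpha$ has measure $1$, we are done.
\end{proof}

It remains to apply Sierpi\'nski's classical argument on wellorderings of the reals.

\begin{thrm}\label{nobp}
There is a universally measurable subset of $\Pw$ which is closed under finite changes and does not have the property of Baire.
\end{thrm}

\begin{proof}
Let the sets $D_\alpha$ be as in Theorem \ref{partition}. Let $\gamma \leq \covM$ be the least ordinal such that $Y = \bigcup_{\alpha < \gamma} D_\alpha$ is nonmeager, and let
$$R = \bigcup \{ D_\alpha \times D_\beta \mid \beta \leq \alpha < \gamma\}.$$
The rectangles $D_\alpha \times D_\beta$ $(\alpha, \beta < \covM)$ are pairwise disjoint, and they are universally measurable by Remark \ref{preim}. Let $\mu$ be a Borel probability measure on $\Pw \times \Pw$. Applying Theorem \ref{partition} to the two marginals of $\mu$, we find countably many of these rectangles whose union has measure $1$. Each of them is contained in $R$ or disjoint from it, so $R$ is $\mu$-measurable. Thus $R$ is universally measurable.

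Suppose that $R$ has the property of Baire. Each nonempty vertical section of $R$ has the form $D_\alpha \cup \bigcup_{\beta < \alpha} D_\beta$ for some $\alpha < \gamma$, and is meager by the choice of $\gamma$. By the Kuratowski--Ulam theorem (8.41 of \cite{Ke}), $R$ is meager. Then so is $Y \times Y$, which is the union of $R$ and its reflection in the diagonal. By the same theorem, comeagerly many vertical sections of $Y \times Y$ are meager. This is impossible, since $Y$ is nonmeager and the section at each point of $Y$ is $Y$.

The set $R$ is closed under finite changes in each coordinate. So its image under the homeomorphism $(x,y) \mapsto \{ 2n \mid n \in x\} \cup \{ 2n+1 \mid n \in y\}$ is as required.
\end{proof}

Every nonempty perfect Polish space has a dense $G_\delta$ subset homeomorphic to $\omega^\omega$. Intersecting the set of Theorem \ref{nobp} with such a subset of $\Pw$ and transferring it by a homeomorphism, we obtain the following.

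\begin{cor}
Every nonempty perfect Polish space, and in particular the real line, has a universally measurable subset without the property of Baire.
\end{cor}

We do not know whether the Filter Dichotomy is equivalent to the statement that all universally measurable uniform filters on $\omega$ are meager.

\end{document}
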